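\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Oo}{\mathcal O}
\newcommand{\R}{\mathcal R}
\newcommand{\X}{\mathcal X}
\newcommand{\id}{\mathrm{id}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\rr}{\mathrm r}
\newcommand{\dd}{\mathrm d}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Prim}{Prim}

\begin{document}
\title{A Kirchberg--Phillips theorem for Fell bundles over \'etale groupoids}
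\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the amenable, pointwise outer Fell bundles over a second countable
Hausdorff \'etale groupoid $G$ whose unit fibers are stable, $\Oo_\infty$-stable
continuous fields of Kirchberg algebras: two of them are isomorphic if and only
if they are $\KK^G$-equivalent. Over inverse semigroups, and for arbitrary
separable nuclear unit fibers, we show that amenable outer bundles are classified,
up to tensoring with $\Oo_2\otimes\K$, by the induced action on the primitive
ideal space.

As an application, every twist over an amenable principal groupoid disappears
after tensoring with $\Oo_2\otimes\K$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Buss and Exel \cite{BE} proved that every regular saturated Fell bundle over an
inverse semigroup comes from a twisted action, and observed that this covers all
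saturated bundles with separable stable fibers. Their theorem says what a Fell
bundle looks like. It does not say when two bundles are isomorphic, because very
different twisted actions may describe the same bundle. The aim of this paper is
to answer that question by means of invariants, for bundles built from the
algebras of Kirchberg and Phillips.

For von Neumann algebras an answer is known. Popa, Shlyakhtenko and Vaes
\cite{PSV} showed that the regular subalgebras of the hyperfinite
$\mathrm{II}_1$ factor which contain their relative commutant are classified by
their type and an amenable measured groupoid.

For $C^*$-algebras the answer is known at two extremes. If the groupoid consists
only of units, the problem is to classify $C^*$-algebras over a space. This was
done by Kirchberg and Phillips over a point \cite{Ph,Ro} and by Kirchberg in
general \cite{Ki}; complete proofs were given by Gabe \cite{G2,Ginf}. If there is
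only one unit, the problem is to classify group actions up to cocycle conjugacy.
After work of many authors, Gabe and Szab\'o \cite{GS} showed that amenable outer
actions of countable groups on stable Kirchberg algebras are classified by
equivariant $\KK$-theory. The $\Oo_2$-stable case is treated by Szab\'o \cite{Sz}
and Suzuki \cite{Su} and, for non-simple algebras, by Pagliero and Szab\'o
\cite{PS}. We are not aware of a corresponding result for general groupoids.

Our main result, Theorem~\ref{main}, provides one. Let $G$ be a second countable
Hausdorff \'etale groupoid. We call a Fell bundle over $G$ a \emph{Kirchberg
bundle} if its unit fiber is a stable, $\Oo_\infty$-stable continuous field of
Kirchberg algebras on which the isotropy acts by outer bimodules. We prove that
\emph{two amenable Kirchberg bundles are isomorphic if and only if they are
$\KK^G$-equivalent}. There is no restriction on the dimension of the unit space or
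on the isotropy groups. If $G$ is amenable, so is every bundle over it.

On the way we obtain a second classification (Theorem~\ref{O2}), valid over
inverse semigroups and for all separable nuclear unit fibers. After tensoring
with $\Oo_2\otimes\K$, an amenable outer bundle is determined by the action on the
primitive ideal space of its unit fiber. This has a consequence for the
topologically nontrivial twists which motivated \cite{BE}: over an amenable
principal groupoid they can be removed altogether by tensoring with
$\Oo_2\otimes\K$ (Corollary~\ref{twists}).

We work with Fell bundles throughout, so that cocycle morphisms become graded
homomorphisms and no cocycle has to be written down. The basic observation
(Theorem~\ref{key}) is that morphisms out of an amenable outer bundle can be
compared by elements of the unit fiber as soon as their restrictions to the unit
fiber can. It takes the place of the absorption arguments in \cite{GS}. With it we
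can follow Gabe's proof \cite{G2} of Kirchberg's embedding theorem, which was
adapted to groups in \cite{PS}. The comparison of morphisms in the sense of Murray
and von Neumann and the use of reparametrizations are also taken from \cite{G2}.

To reach $\KK^G$ we use an idea of Phillips \cite{Ph}: organize the morphisms into
a functor and apply Higson's characterization of Kasparov theory \cite{H1}. Our
functor is the $K_0$-group of a relative commutant in a sequence algebra, of the
kind used in \cite{Ginf}. It is split exact by inspection, so a theorem of Higson
\cite{H2} makes it homotopy invariant. We therefore need no equivariant stable
uniqueness theorem. The price is that, unlike \cite{GS}, we do not show that the
isomorphism induces a prescribed $\KK^G$-class. We also do not treat
non-Hausdorff or non-\'etale groupoids.

\section{Outer and amenable Fell bundles}

In this section we fix terminology, introduce our two hypotheses and record the
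facts about $C^*$-algebras that we shall import.

Throughout, $S$ is a countable inverse semigroup with unit $1$, and all Fell
bundles are saturated. A missing unit can be adjoined, with the algebra generated
by the fibers over idempotents as its fiber. A product of subspaces means its
closed linear span. We write $x\approx y$ when $\|x-y\|$ can be made arbitrarily
small by the choices being described.

\begin{definition}
A \emph{grading} of a $C^*$-algebra $D$ is a family of closed subspaces
$\{D_s\}_{s\in S}$ with $D_sD_t\subseteq D_{st}$, $D_s^*=D_{s^*}$, and
$D_s\subseteq D_t$ for $s\le t$. Their elements are called \emph{homogeneous}. A
\emph{morphism} is a $^*$-homomorphism preserving the gradings. A multiplier of
$D$ has \emph{degree one} if it multiplies each $D_s$ into itself on both sides.
For $b\in D_1$, we write $\gen b$ for the closed ideal of $D_1$ generated by $b$.
\end{definition}

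The full cross-sectional algebra $C^*(\A)$ of a Fell bundle $\A$ is graded by the
fibers $\A_s$ (see \cite{Ex2}). By its universal property, a morphism out of
$C^*(\A)$ may be defined fiber by fiber, and only the fibers of the target matter.
We write $A=\A_1$ for the unit fiber. It contains an approximate unit for
$C^*(\A)$, and its multipliers have degree one. The semigroup acts on the ideals
of $A$ by $s\cdot I=\A_sI\A_s^*$, and one has $I\A_s=\A_s(s^*\cdot I)$.

If $P$ is nuclear, we grade $D\otimes P$ by $D_s\otimes P$, so that
$C^*(\A)\otimes P=C^*(\A\otimes P)$. The sequence algebra
$D_\infty=\ell^\infty(D)/c_0(D)$ is graded by the spaces $(D_s)_\infty$ and
contains $D$ as the constant sequences. A \emph{reparametrization} is a map
$\eta\colon\mathbb N\to\mathbb N$ with $\eta(n)\to\infty$. It induces a morphism
$\eta^*(d_n)=(d_{\eta(n)})$ of $D_\infty$ which fixes $D$.

\begin{definition}\label{def}
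Let $\A$ be a Fell bundle with a conditional expectation $E\colon C^*(\A)\to A$
which maps each $\A_s$ into the closed span of the fibers $\A_e$, for idempotents
$e\le s$.
\begin{enumerate}
\item $\A$ is \emph{outer} if, for every finite set $F$ of homogeneous elements,
there are $a_1,\dots,a_m\in A$ with $\sum_ka_k^*xa_k\approx E(x)$ for $x\in F$.
\item $\A$ is \emph{amenable} if, for every such $F$, there are finitely many
$s_i\in S$, $y_i\in\A_{s_i}$ and $z_i\in\A_{s_i^*}$ with
\begin{equation}\label{AP}
\sum_{i,j}z_i^*E(y_i^*xy_j)z_j\approx x\qquad\text{for }x\in F.
\end{equation}
\item $\A$ is \emph{admissible} if it is outer and amenable, its fibers are
separable, and $A$ is nuclear.
\end{enumerate}
\end{definition}

Condition (2) is a form of Exel's approximation property \cite{Ex1,BM}. Both
conditions are verified for bundles over groupoids in Section~\ref{groupoids}.

\begin{remark}\label{norm}
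Let $e$ be taken from an approximate unit of $A$. Apply (1) or (2) to the elements
$e^2$ and $exe$, and replace $a_k$ by $ea_k$, or $y_j$ by $ey_j$. The
approximating completely positive maps then have norm at most $1+\varepsilon$. So
it suffices to check the conditions on dense subspaces of the fibers, as long as
these contain $e^2$ and the $exe$. It also follows that $\A\otimes P$ is
admissible whenever $\A$ is admissible and $P$ is separable and nuclear.
\end{remark}

We shall use the following two known results. The first goes back to Kirchberg
and R\o rdam, and the second is due to Kirchberg.

\begin{theorem}[{\cite[Theorem~3.3]{G2}}]\label{dom}
Let $A$ be nuclear, let $\varphi\colon A\to P$ be a $^*$-homomorphism, and let
$\rho\colon A\to P$ be completely positive with $\rho(a)\in\gen{\varphi(a)}$ for
all $a\ge0$. Then $\rho$ is a pointwise limit of maps
$a\mapsto\sum_lw_l^*\varphi(a)w_l$ with finitely many $w_l\in P$.
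\end{theorem}

\begin{theorem}[\cite{Ki,G2}]\label{kir}
If $A$ and $B$ are separable and nuclear, every isomorphism between their ideal
lattices is induced by an isomorphism
$A\otimes\Oo_2\otimes\K\to B\otimes\Oo_2\otimes\K$.
\end{theorem}

\begin{lemma}\label{uniform}
Let $P\cong P\otimes\Oo_\infty$, let $p\in P_+$ and $\delta>0$, and let $J$ be the
ideal of $P$ generated by $(p-\delta)_+$. Then $J_\infty$ lies in the ideal of
$P_\infty$ generated by $p$.
\end{lemma}
\begin{proof}
The algebra $P$ is purely infinite in the sense of \cite{KR}. Hence every positive
contraction in $J$ is approximately of the form $w^*(p-\delta)_+w$. This equals
$w'^*pw'$ for $w'=g(p)w$, where $g(t)^2=(t-\delta)_+/t$, and
$\|w'\|^2\le\delta^{-1}\|w^*(p-\delta)_+w\|$. The bound is uniform, which gives the
assertion.
\end{proof}

\section{Comparison of morphisms}

In this section $\A$ is a Fell bundle with separable fibers and $C=C^*(\A)$. The
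graded algebra $D$ is assumed to be \emph{stable}, that is, of the form
$D'\otimes\K$. We often use the \emph{diagonal argument}: if countably many norm
conditions on a contraction in $(D_1)_\infty$ can be met approximately, finitely
many at a time, then they can all be met exactly.

Given morphisms $\varphi,\psi\colon C\to D_\infty$, let $\Hom(\varphi,\psi)$ be the
space of all $v\in(D_1)_\infty$ with $v\varphi(x)=\psi(x)v$ for $x\in C$, modulo
those with $v\varphi(C)=0$. These spaces form a $C^*$-category. The unit of
$\End(\varphi)$ is represented by a positive contraction $1_\varphi$ acting as a
unit on $\varphi(C)$, which exists by the diagonal argument. Two isometries in
$\mathcal M(\K)$ with complementary ranges provide direct sums. A projection
$q\in\End(\varphi)$ defines a morphism $q\varphi$, and $\varphi$ is the direct sum
of $q\varphi$ and $(1-q)\varphi$.We write $\varphi\precsim\psi$ if $\Hom(\varphi,\psi)$ contains an isometry; in
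this case $\gen{\varphi(a)}\subseteq\gen{\psi(a)}$ for $a\in A_+$. We write
$\varphi\cong\psi$ if it contains a unitary. The latter relation is preserved by
composition on either side with a morphism of graded algebras.

\begin{lemma}\label{unitary}
One has $\varphi\cong\psi$ if and only if $\psi=u\varphi(\cdot)u^*$ for a sequence
$u=(u_n)$ of unitary multipliers of $D$ of degree one.
\end{lemma}
\begin{proof}
Given $u$, use $u1_\varphi$. Conversely, represent a unitary in
$\Hom(\varphi,\psi)$ by contractions $v_n\in D_1'\otimes M_{k_n}$. Let $u_n$ be the
Halmos dilation of $v_n$ in $(D_1')^\sim\otimes M_{2k_n}$, extended by the
identity. Since $v^*v\varphi(x)=\varphi(x)$, we have $u\varphi(x)=v\varphi(x)$ for
all $x$. Therefore $u\varphi(x)u^*=v\varphi(x)v^*=\psi(x)$.
\end{proof}

The next two lemmas are graded versions of familiar intertwining arguments.

\begin{lemma}\label{one}
If $\varphi\colon C\to D_\infty$ satisfies $\eta^*\varphi\cong\varphi$ for all
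reparametrizations $\eta$, then $\varphi\cong\varphi_0$ for a morphism
$\varphi_0\colon C\to D$.
\end{lemma}
\begin{proof}
Choose $x_i\in\A_{s_i}$ so that $\{x_i:s_i=s\}$ is dense in $\A_s$ for every $s$,
and represent $\varphi(x_i)$ by a sequence $(x_{i,n})_n$ in $D_{s_i}$. For each $k$
there is $N_k$ such that, whenever $m,n\ge N_k$, some unitary $u$ of degree one
satisfies $\|ux_{i,m}u^*-x_{i,n}\|<2^{-k}$ for $i\le k$. Otherwise the offending
pairs $(m,n)$ would give two reparametrizations of $\varphi$ which contradict
Lemma~\ref{unitary}.

Take $N_k$ strictly increasing and put $\eta(k)=N_k$. Inductively we find unitaries
$u_k$ of degree one such that $(u_kx_{i,N_k}u_k^*)_k$ converges for every $i$. Then
$u\,\eta^*\varphi(\cdot)u^*$ takes values in $D$.
\end{proof}

\begin{lemma}\label{two}
Let $C$ and $D$ be stable cross-sectional algebras of separable bundles, and let
$\varphi\colon C\to D$ and $\psi\colon D\to C$ be morphisms with
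$\psi\varphi\cong\id$ and $\varphi\psi\cong\id$. Then there is an isomorphism of
graded algebras $C\to D$. It and its inverse are pointwise limits of conjugates of
$\varphi$ and $\psi$ by unitaries of degree one.
\end{lemma}
\begin{proof}
Conjugating $\varphi$ or $\psi$ does not affect the hypothesis. By
Lemma~\ref{unitary} we may therefore choose, in turn, conjugates $\varphi_n$ and
$\psi_n$ and increasing finite sets $F_n\subseteq C$ and $F_n'\subseteq D$ with
dense unions, such that $\varphi_n(F_n)\subseteq F_n'$,
$\psi_n(F_n')\subseteq F_{n+1}$, and $\psi_n\varphi_n$ and $\varphi_{n+1}\psi_n$
are within $2^{-n}$ of the identity on $F_n$ and $F_n'$, respectively. Both
sequences converge pointwise, and the limits are mutually inverse morphisms.
\end{proof}

\begin{lemma}\label{exact}
Let $\varphi,\psi\colon C\to D_\infty$ be morphisms, and let $b\in(D_1)_\infty$ be
a positive contraction commuting with $\psi(C)$. Suppose that for every finite set
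$F$ of homogeneous elements there is $c\in(D_1)_\infty$ with
$c^*\varphi(x)c\approx b\psi(x)$ for $x\in F$. Then $b=v^*v$ in $\End(\psi)$ for
some $v\in\Hom(\psi,\varphi)$.
\end{lemma}
\begin{proof}
Given $F$, choose a positive contraction $e\in A$ with $ex\approx x\approx xe$ for
$x\in F$. Choose $c$ for the elements $e^2$, $exe$, $ex^*e$ and $ex^*xe$, and put
$v=\varphi(e)c$. Then $v^*v\approx b\psi(e^2)$, so $v$ is nearly a contraction and
$v^*v\psi(x)\approx b\psi(x)$. Also $v^*\varphi(y)v\approx b\psi(y)$ for
$y=x,x^*,x^*x$. Hence, on expanding,
\[
\bigl(\varphi(x)v-v\psi(x)\bigr)^*\bigl(\varphi(x)v-v\psi(x)\bigr)
\approx(1-1-1+1)\,b\psi(x^*x)=0.
\]
The diagonal argument finishes the proof.
\end{proof}

Suppose that $D=D'\otimes\Oo_n\otimes\K$, with $n=2$ or $n=\infty$. Then
\begin{equation}\label{central}
\begin{gathered}
\text{every separable subset of $D_\infty$ commutes}\\
\text{with a unital copy of $\Oo_n$ in $(1\otimes\Oo_n\otimes1)_\infty$.}
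\end{gathered}
\end{equation}
Indeed, $\Oo_n$ is isomorphic to its infinite tensor power, and one uses a
sufficiently remote tensor factor in each coordinate. In particular, $\End(\varphi)$
contains $\Oo_n$ unitally for every nonzero $\varphi$.

We now come to the result on which the paper rests.

\begin{theorem}\label{key}
Let $\A$ be admissible and let $D=D'\otimes\Oo_n\otimes\K$, with $n=2$ or
$n=\infty$. Let $\varphi,\psi\colon C\to D_\infty$ be morphisms and let
$b\in(D_1)_\infty$ be a positive contraction commuting with $\psi(C)$. If
\[
b\psi(a)\in\gen{\varphi(a)}\qquad\text{for all }a\in A_+,
\]
then $b=v^*v$ in $\End(\psi)$ for some $v\in\Hom(\psi,\varphi)$.
\end{theorem}
\begin{proof}
Let $F$ be a finite set of homogeneous elements. First choose $y_i,z_i$ as in
\eqref{AP}. Next apply Theorem~\ref{dom} to the map $a\mapsto b\psi(a)$ from $A$ to
$(D_1)_\infty$ and the elements $E(y_i^*xy_j)$, obtaining $w_l\in(D_1)_\infty$.
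Finally choose $a_k$ as in Definition~\ref{def}(1) for the elements $y_i^*xy_j$.
For $x\in F$ we get
\begin{align*}
b\psi(x)&\approx\sum_{i,j}\psi(z_i)^*\,b\psi\bigl(E(y_i^*xy_j)\bigr)\,\psi(z_j)\\
&\approx\sum_{i,j,l}\psi(z_i)^*w_l^*\,\varphi\bigl(E(y_i^*xy_j)\bigr)\,w_l\psi(z_j)
\approx\sum_{k,l}c_{kl}^*\varphi(x)c_{kl},
\end{align*}
where
\[
c_{kl}=\sum_j\varphi(y_ja_k)\,w_l\,\psi(z_j).
\]
The $j$th summand has degree $s_js_j^*\le1$, so $c_{kl}\in(D_1)_\infty$. By
\eqref{central} there are isometries $t_{kl}$ of degree one with orthogonal ranges
which commute with $\varphi(C)$. Then $c=\sum t_{kl}c_{kl}$ satisfies
$c^*\varphi(x)c\approx b\psi(x)$, and Lemma~\ref{exact} applies.
\end{proof}

\begin{corollary}\label{unique}
Let $\A$ be admissible and let $D=D'\otimes\Oo_2\otimes\K$. If
$\varphi,\psi\colon C\to D_\infty$ satisfy $\gen{\varphi(a)}=\gen{\psi(a)}$ for all
$a\in A_+$, then $\varphi\cong\psi$.
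\end{corollary}
\begin{proof}
Theorem~\ref{key} with $b=1_\psi$ gives $\varphi\cong\psi\oplus\chi$ for some
$\chi$. By \eqref{central} we have $\psi\oplus\psi\cong\psi$, and therefore
$\psi\oplus\varphi\cong\varphi$. By symmetry, $\psi\oplus\varphi\cong\psi$.
\end{proof}

\section{Existence of morphisms}

We now construct morphisms with a prescribed effect on ideals, and deduce our
first classification theorem. An isomorphism $\Lambda$ between the ideal lattices
of $A$ and $B$ is \emph{equivariant} if $\Lambda(s\cdot I)=s\cdot\Lambda(I)$ for all
$s$ and $I$. This is the same as a conjugacy between the actions of $S$ on
$\Prim A$ and $\Prim B$.

\begin{theorem}\label{exist}
Let $\A$ be admissible, let $\B$ be any separable Fell bundle over $S$ with nuclear
unit fiber $B$, and let $\Lambda$ be an equivariant isomorphism from the ideal
lattice of $A$ to that of $B$. Then there is a morphism
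$\varphi\colon C^*(\A)\to C^*(\B)\otimes\Oo_2\otimes\K$ such that
$\gen{\varphi(a)}=\Lambda(\gen a)\otimes\Oo_2\otimes\K$ for all $a\in A_+$.
\end{theorem}
\begin{proof}
Replace $\B$ by $\B\otimes\Oo_2\otimes\K$, and put $C=C^*(\A)$ and $D=C^*(\B)$. By
Theorem~\ref{kir} there is a $^*$-homomorphism $\rho\colon A\to B$ such that
$\rho(I)$ generates $\Lambda(I)$ for every ideal $I$. For an idempotent $e$ we have
$\Lambda(\A_e)=\Lambda(e\cdot A)=\B_e$. Hence $\rho(E(\A_s))\subseteq\B_s$ for all
$s$.

\emph{Step 1: a representation by multipliers.} Complete $C\odot D$ to a Hilbert
$D$-module for the inner product
\[
(y\otimes z\mid y'\otimes z')=z^*\rho(E(y^*y'))z',
\]
and let $C$ act on it by left multiplication. Note that
$ya\otimes z=y\otimes\rho(a)z$ for $a\in A$. Let $\X$ be the closed span of the
vectors $y\otimes z$ with $y\in\A_s$, $z\in\B_{s^*}$ and $s\in S$. Their inner
products lie in spaces $\B_s\B_{s^*s'}\B_{s'^*}\subseteq B$, so $\X$ is a countably
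generated Hilbert $B$-module. We claim that, for $t\in S$ and ideals $I$ of $A$,
\begin{equation}\label{module}
\A_t\X\subseteq\X\B_t,\qquad I\X\subseteq\X\Lambda(I).
\end{equation}
Let $y\in\A_s$ and $z\in\B_{s^*}$. For $x\in\A_t$, factor $xy=y'a$ with
$y'\in\A_{ts}$ and $a\in\A_{(ts)^*ts}$. Then $xy\otimes z=y'\otimes\rho(a)z$, and
$\rho(a)z\in\B_{s^*t^*t}=\B_{(ts)^*}\B_t$. This proves the first inclusion. The
second follows from $I\A_s=\A_s(s^*\cdot I)$ and
\[
\rho(s^*\cdot I)\B_{s^*}\subseteq(s^*\cdot\Lambda(I))\B_{s^*}
\subseteq\B_{s^*}\Lambda(I).
\]

Since $B$ is stable, Kasparov's stabilization theorem identifies $\X$ with a direct
summand of $B$, and hence $\X D\cong\X\otimes_BD$ with a direct summand of $D$. By
\eqref{module} we obtain a $^*$-homomorphism $\pi\colon C\to\mathcal M(D)$ with
$\pi(\A_t)B\subseteq\B_t$ and $\pi(I)B\subseteq\Lambda(I)$. The inner products of
the vectors with $s=1$ show that $B\pi(a)B$ is all of $\gen{\rho(a)}$ for
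$a\in A_+$.

\emph{Step 2: a morphism out of the suspension.} An approximate unit of $B$ is one
for $D$. Taking convex combinations, we get an approximate unit $(e_n)$ of $B$
which asymptotically commutes with $\pi(C)$. Choose $h\in\Oo_2$ positive with
spectrum $[0,1]$, and define a morphism
\[
\Theta\colon C_0(0,1)\otimes C\to(D\otimes\Oo_2)_\infty,\qquad
\Theta(f\otimes x)=\bigl(f(e_n\otimes h)(\pi(x)\otimes1)\bigr)_n.
\]
We claim that
\begin{equation}\label{ideals}
\gen{\Theta(f\otimes a)}=\gen{\rho(a)\otimes1}\qquad
\text{for }0\ne f\ge0\text{ and }a\in A_+.
\end{equation}
For $b\in B$, the product $\Theta(f\otimes a)(b\otimes1)$ is the constant
$\pi(a)b\otimes f(h)$. Since $\Oo_2$ is simple, this gives one inclusion. For the
other, every term of $\Theta(f\otimes(a-\delta)_+)$ lies in the ideal generated by
$(\rho(a)\otimes1-\delta)_+$. Apply Lemma~\ref{uniform} and let $\delta\to0$.

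\emph{Step 3: removing the suspension.} Identify $(0,1)$ with $\mathbb R$, and let
$\sigma$ be translation by $1$. Every ideal of $C_0(\mathbb R)\otimes A$ is
generated by the positive elementary tensors it contains. So \eqref{ideals} shows
that $\Theta$ and $\Theta\circ(\sigma\otimes\id)$ satisfy the hypothesis of
Corollary~\ref{unique}, for the admissible bundle $C_0(\mathbb R)\otimes\A$. By
Lemma~\ref{unitary} they are conjugate by a unitary $u$ of degree one. The pair
$(\Theta,u)$ integrates to a morphism
\[
\Psi\colon(C_0(\mathbb R)\rtimes_\sigma\mathbb Z)\otimes C\to(D\otimes\Oo_2)_\infty.
\]
The algebra $C_0(\mathbb R)\rtimes\mathbb Z\cong C(\mathbb T)\otimes\K$ contains a
full projection $p$. Put $\varphi(x)=\Psi(p\otimes x)$. Since $p\otimes a$ and
$C_0(\mathbb R)\otimes a$ generate the same ideal, \eqref{ideals} gives
$\gen{\varphi(a)}=\gen{\rho(a)\otimes1}$ for $a\in A_+$.

As $\rho(a)\otimes1$ is constant, every $\eta^*\varphi$ has the same property. So
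$\eta^*\varphi\cong\varphi$ by Corollary~\ref{unique}, and by Lemma~\ref{one} we may
assume that $\varphi$ takes values in $D\otimes\Oo_2$. Two constants generate the
same ideal of a sequence algebra only if they do so in the algebra itself. It
remains to use $\Oo_2\otimes\Oo_2\cong\Oo_2$.
\end{proof}

\begin{theorem}\label{O2}
Let $\A$ and $\B$ be admissible Fell bundles over $S$. Then
\[
\A\otimes\Oo_2\otimes\K\cong\B\otimes\Oo_2\otimes\K
\]
if and only if the actions of $S$ on $\Prim A$ and $\Prim B$ are conjugate. Every
conjugacy is induced by an isomorphism.
\end{theorem}
\begin{proof}
Necessity is clear. Given a conjugacy $\Lambda$, Theorem~\ref{exist} provides
morphisms in both directions between the two tensored bundles, inducing $\Lambda$
and $\Lambda^{-1}$. By Corollary~\ref{unique} they satisfy the hypothesis of
Lemma~\ref{two}. The resulting isomorphism maps each ideal $I$ into $\Lambda(I)$,
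and its inverse maps $\Lambda(I)$ into $I$.
\end{proof}

\section{Kirchberg bundles}\label{groupoids}

From now on $G$ is a second countable Hausdorff \'etale groupoid, with unit space
$X$ and range and source maps $\rr,\dd$. In this section we verify our hypotheses
for bundles over $G$ and prove an absorption theorem.

Fix a countable inverse semigroup $S$ of open bisections which contains $X$ and is
a basis for $G$. A Fell bundle $\A$ over $G$ yields one over $S$, with $\A_s$ the
space of continuous sections over $s$ vanishing at infinity. For $\gamma\in s$, the
fiber $\A_\gamma$ is the quotient of $\A_s$ by the closed span of the $\A_t$ with
$\gamma\notin t\subseteq s$. Hence isomorphisms over $S$ are the same as
isomorphisms over $G$, where these always cover the identity of $G$. Restriction of
sections to $X$ gives the expectation $E$. We write $A(U)$ for the ideal belonging
to an open set $U\subseteq X$, and we abbreviate
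\[
\Oo=\Oo_\infty\otimes\K.
\]

\begin{definition}
A separable Fell bundle $\A$ over $G$ is a \emph{Kirchberg bundle} if
\begin{enumerate}
\item $A$ is nuclear, stable and $\Oo_\infty$-stable;
\item $A$ is a continuous field over $X$ with nonzero simple fibers $A_u$, so that
$\Prim A=X$;
\item for every arrow $\gamma\ne u$ from a unit $u$ to itself, the $A_u$-bimodule
$\A_\gamma$ is not isomorphic to $A_u$.
\end{enumerate}
\end{definition}

Each $A_u$ is then a stable Kirchberg algebra. Conversely, if $X$ is finite
dimensional, every separable continuous field of stable Kirchberg algebras
satisfies (1), by \cite{HRW}. Condition (3) is vacuous when $G$ is principal.

\begin{proposition}\label{amen}
If $G$ is amenable, then every Fell bundle over $G$ is amenable.
\end{proposition}
\begin{proof}
There are functions $\xi\in C_c(G)_+$ for which
$h(\gamma)=\sum_{\rr(\alpha)=\rr(\gamma)}\xi(\alpha)\xi(\gamma^{-1}\alpha)$ is
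bounded by $1$ and is as close to $1$ as we like on a given compact set. Write
$\xi=\sum_k\xi_k$ with $\xi_k\in C_c(s_k)$ and $s_k\in S$, and let
$f_k\in C_c(\rr(s_k))$ correspond to $\xi_k$. Choose $y_{kl}\in\A_{s_k}$ such that
$e_k=\sum_ly_{kl}y_{kl}^*$ is a term of an approximate unit of $\A_{s_ks_k^*}$, and
put $z_{kl}=y_{kl}^*f_k$. For homogeneous $x$, the left side of \eqref{AP} takes at
$\gamma$ the value
\[
\sum_{k,k'}\ \sum_{\rr(\alpha)=\rr(\gamma)}\xi_k(\alpha)\xi_{k'}(\gamma^{-1}\alpha)\,
e_k(\rr(\gamma))\,x(\gamma)\,e_{k'}(\dd(\gamma)).
\]
Along the approximate units this tends uniformly to $h(\gamma)x(\gamma)$.
\end{proof}

For a group, the same computation with $A$-valued functions $\xi$ shows that the
approximation property of \cite{Ex1} implies amenability in our sense.

\begin{proposition}\label{outer}
Every Kirchberg bundle is outer. Moreover, in Definition~\ref{def}(1) a single
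element $a\in A$ suffices.
\end{proposition}
\begin{proof}
By Remark~\ref{norm} we may assume that $F=F_0\cup F_1$ consists of compactly
supported homogeneous sections, with $F_0\subseteq A$ and with those in $F_1$
vanishing on $X$. Fix $\varepsilon>0$.

\emph{Step 1: one fiber.} Fix $u\in X$ and put $P=A_u$. Let $M_0\subseteq P$ be the
set of values of $F_0$ at $u$, and let $M_1$ be the finite set of nonzero values of
$F_1$ at arrows from $u$ to $u$. Let $\omega$ be a pure state of $P$. The identity
of $P$ factors approximately through matrix algebras. Completely positive maps out
of $M_n$ are finite sums of maps $(\lambda_{ij})\mapsto\sum\lambda_{ij}b_i^*b_j$.
Since the irreducible representation belonging to $\omega$ is faithful and contains
no nonzero compact operators, completely positive maps into $M_N$ are limits of maps
$m\mapsto(\omega(c_i^*mc_j))$, by the matrix form of Glimm's lemma
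\cite[Section~1.7]{BO}. So there are $b_j,c_j\in P$ with
\[
\sum_{i,j}\omega(c_i^*mc_j)b_i^*b_j\approx m\qquad\text{for }m\in M_0.
\]
By excision \cite{AAP} there is a nonzero hereditary subalgebra of $P$ all of whose
positive contractions $e$ satisfy $ec_i^*mc_je\approx\omega(c_i^*mc_j)e^2$ for
$m\in M_0$. As $P$ is stable, the bimodules containing $M_1$ come from outer
automorphisms \cite{BGR}. Repeated use of Kishimoto's lemma \cite[Lemma~1.1]{Kis}
therefore gives such an $e$ of norm one with $ec_i^*mc_je\approx0$ for $m\in M_1$.
Since $P$ is purely infinite and simple, there is $w\in P$ with $\|w\|\le2$ and
$w^*e^2wb_j\approx b_j$ for all $j$. Then $a_u=\sum_jc_jewb_j$ satisfies
$a_u^*ma_u\approx m$ on $M_0$ and $a_u^*ma_u\approx0$ on $M_1$.

\emph{Step 2: gluing.} Lift $a_u$ to $A$. There is a neighborhood $V_u$ of $u$ such
that
\begin{equation}\label{local}
\bigl\|\bigl(a_u^*xa_u-E(x)\bigr)(\gamma)\bigr\|<\varepsilon\qquad
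\text{for }x\in F\text{ and }\rr(\gamma),\dd(\gamma)\in V_u,
\end{equation}
because the arrows violating the inequality form a compact set with no arrow from
$u$ to $u$. Choose finitely many $u$ and $f_u\in C_c(V_u)_+$ such that
$\sum f_u^2\le1$, with equality on the supports of $F_0$. Put $g_u=f_ua_u$. Since
$\sum_uf_u(\rr(\gamma))f_u(\dd(\gamma))\le1$, \eqref{local} gives
\begin{equation}\label{glued}
\Bigl\|\sum_ug_u^*xg_u-x\Bigr\|\le\varepsilon\quad(x\in F_0),\qquad
\Bigl\|\sum_uk_u^*g_u^*xg_uk_u\Bigr\|\le\varepsilon\quad(x\in F_1),
\end{equation}
for arbitrary contractions $k_u\in\mathcal M(A)$. Taking $k_u=1$ shows that $\A$ is
outer.

\emph{Step 3: removing cross terms.} We claim that, given $w\in\A_s$ and a finite
set $M\subseteq A$, there are contractions $k,k'\in A$ with $k^*wk'\approx0$ and
$k^*mk\approx m\approx k'^*mk'$ for $m\in M$. The algebra
$L=\left(\begin{smallmatrix}A&\A_s\\\A_{s^*}&A\end{smallmatrix}\right)$ has an ideal
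Morita equivalent to $\A_{ss^*}$, with quotient $A/\A_{ss^*}\oplus A/\A_{s^*s}$. So
it is $\Oo_\infty$-stable by \cite{TW}. Let $e_1,e_2$ be the copies, in the two
diagonal corners, of a term of an approximate unit of $A$. Choose approximately
central isometries $t_1,t_2\in\mathcal M(L)$ with orthogonal ranges. Then
$k=e_1t_1e_1$ and $k'=e_2t_2e_2$ prove the claim.

Start with $k_u=1$ and go through the finitely many triples $(u,u',x)$ with
$u\ne u'$ and $x\in F$. For each, apply the claim to $w=k_u^*g_u^*xg_{u'}k_{u'}$ and
replace $k_u,k_{u'}$ by $k_uk,k_{u'}k'$. Cross terms that are already small stay
small, and a suitable choice of $M$ preserves
$k_v^*g_v^*yg_vk_v\approx g_v^*yg_v$ for all $v$ and all $y\in F_0$. By
\eqref{glued}, the element $a=\sum g_uk_u$ then satisfies
$\|a^*xa-E(x)\|<2\varepsilon$ for $x\in F$.
\end{proof}

If $G$ is principal, Step~2 works for any Fell bundle, with $a_u$ taken from an
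approximate unit. So Theorem~\ref{O2} applies to all separable bundles with nuclear
unit fiber over an amenable principal groupoid.

\begin{theorem}\label{absorb}
An amenable Kirchberg bundle $\A$ is admissible, and $\A\cong\A\otimes\Oo$.
\end{theorem}
\begin{proof}
Admissibility follows from Proposition~\ref{outer}. Put $C=C^*(\A)$. As $A$ is
stable, $\mathcal M(A)$ contains a sequence of isometries whose range projections
sum strictly to $1$. These have degree one, so $C\cong C\otimes\K$ as graded
algebras.

Given a finite set $F$ of homogeneous elements, choose $y_i,z_i$ as in \eqref{AP}.
Then choose $a$ as in Proposition~\ref{outer} for the elements $y_i^*xy_j$, and
approximately central isometries $t_1,t_2\in\mathcal M(A)$ with orthogonal ranges.
The elements $c_k=\sum_jy_jat_kz_j$ lie in $A$ and satisfy
$c_k^*xc_l\approx\delta_{kl}x$ for $x\in F$. By Lemma~\ref{exact},
$\id\oplus\id\precsim\id$. Hence there is a unital embedding
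$j\colon\Oo_\infty\to\End(\id)$.

The rest is the usual absorption argument (compare \cite{TW}). For a morphism
$\chi$ out of $C$, each unital embedding $i\colon\Oo_\infty\to\End(\chi)$ gives a
morphism $\chi_i(x\otimes t)=i(t)\chi(x)$ out of $C\otimes\Oo_\infty$. Two such
embeddings $i,i'$ with commuting ranges are approximately unitarily equivalent,
because the flip of $\Oo_\infty\otimes\Oo_\infty$ is approximately inner. By the
diagonal argument, $\chi_i\cong\chi_{i'}$.

Given $\eta$, a fast enough reparametrization of $j$ commutes with both $j$ and
$\eta^*j$. Hence $\eta^*\id_j\cong\id_j$, and Lemma~\ref{one} gives a morphism
$\kappa\colon C\otimes\Oo_\infty\to C$ with $\kappa\cong\id_j$. Let
$\iota(x)=x\otimes1$. Then $\kappa\iota\cong\id$. Also $\iota\kappa\cong\id$, since
$j\otimes1$ and $1\otimes\id$ are commuting unital embeddings of $\Oo_\infty$ into
$\End(\iota)$. Now apply Lemma~\ref{two}.
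\end{proof}

\section{Relation to Kasparov theory}

In this section we prove the main theorem. A \emph{$G$-algebra} is a
$C_0(X)$-algebra with a continuous action of $G$, and $\KK^G$ is Le Gall's category
of separable $G$-algebras \cite{LG}. Each $G$-algebra $B$ has a semidirect product
Fell bundle $\B$. Isomorphism of two such bundles is the same as cocycle conjugacy
of the actions.

Every separable Fell bundle over $G$ is Morita equivalent to a semidirect product
bundle \cite{IKSW}. Morita equivalent bundles become isomorphic after tensoring
with $\K$, by \cite{BGR} applied to the unit fiber of the linking bundle. So a
bundle with stable unit fiber is isomorphic to the bundle of a $G$-algebra, which
is unique up to Morita equivalence. We call two bundles \emph{$\KK^G$-equivalent}
if the $G$-algebras obtained in this way from their stabilizations are.

A functor from $G$-algebras to abelian groups is \emph{Morita invariant} if it
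inverts the inclusion $pLp\subseteq L$ for each full invariant projection
$p\in\mathcal M(L)$. The following universal property is due to Higson \cite{H1}
and, for groups, to Thomsen \cite{Th}. We include the proof for groupoids, since we
need the last assertion.

\begin{proposition}\label{universal}
Let $H$ be a split exact, homotopy invariant and Morita invariant functor from
separable $G$-algebras to abelian groups. Then every $x\in\KK^G(A,B)$ induces a map
$x_*\colon H(A)\to H(B)$, with $1_*=\id$ and $(x\otimes y)_*=y_*x_*$. These maps
commute with all natural transformations between such functors.
\end{proposition}
\begin{proof}
Take a cycle $(\E,\pi,T)$ for $x$. By functional calculus we make $T$ a self-adjoint
contraction. Then we add the oppositely graded copy of $\E$ with the zero
representation, and dilate $T$ to a self-adjoint unitary. This standard
normalization does not change the class and commutes with change of coefficients.
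The grading projections $t_{11},t_{22}$ and the operators $t_{12}=t_{11}T$,
$t_{21}=t_{22}T$ are matrix units. Put $K=\K(\E)$ and
\[
\hat A=\Bigl\{(m,k)\in M_2(A)\oplus\mathcal L(\E):
k-\sum\pi(m_{ij})t_{ij}\in K\Bigr\}.
\]
The conditions on a cycle imply that $\hat A$ is a $G$-algebra and an extension of
$M_2(A)$ by $K$. Let $j\colon K\to\hat A$ be the inclusion. There are equivariant
homomorphisms $\iota_n(a)=(ae_{nn},\pi(a)t_{nn})$, for $n=1,2$. The invariant
projection $(e_{22},t_{22})$ is full and cuts out an extension which is split by
$\iota_2$. Hence
\[
0\to H(K)\xrightarrow{j_*}H(\hat A)\to H(M_2(A))\to0
\]
is exact, and $\iota_{1*}-\iota_{2*}=j_*\partial$ for a unique
$\partial\colon H(A)\to H(K)$. Define $x_*$ as $\partial$ followed by
$H(K)\to H(\K(\E\oplus B))\cong H(B)$.

The construction commutes with natural transformations and is natural in $B$.
Naturality for the evaluations on $C([0,1],B)$ shows that $x_*$ depends only on the
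class $x$. It is additive in $x$, because addition in both $\KK^G(A,B)$ and $H(B)$
is induced by the homomorphisms $B\oplus B\to M_2(B)\leftarrow B$. For the identity
cycle, $\hat A=M_2(A)\oplus M_2(A)$ and $\partial$ is induced by a corner embedding,
so $1_*=\id$.

For products, let $x'\in\KK^G(A,K)$ be the class of $(K,\pi,T)$, graded by left
multiplication by $t_{11}-t_{22}$. Then $x$ is the image of $x'$ under
$K\to\K(\E\oplus B)\leftarrow B$. The module
$\{\xi\in C([0,1],\hat A):\xi(0)\in K\}$, with the representation
$\iota_1+\iota_2$ and the operator $(e_{12}+e_{21},T)$, is a homotopy showing that
$x'\otimes[j]=[\iota_1]-[\iota_2]$. For $w\in\KK^G(A_0,A)$, naturality and
additivity now give
\[
j_*(w\otimes x')_*=(\iota_{1*}-\iota_{2*})w_*=j_*\partial w_*.
\]
Cancelling $j_*$ and passing to $B$ yields $(w\otimes x)_*=x_*w_*$.
\end{proof}

We next build a functor of this kind out of morphisms. Fix an amenable Kirchberg
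bundle $\A$ and put $C=C^*(\A)$. For a $G$-algebra $B$, put
$D(B)=C^*(\B)\otimes\Oo$, and let $B^+=B\oplus C_0(X)$ be the fiberwise
unitization.

\begin{definition}
Let $N(B)$ be the Grothendieck group of the monoid of $\cong$-classes of morphisms
$C\to D(B)_\infty$, and put
\[
H_\A(B)=\ker\bigl(N(B^+)\to N(C_0(X))\bigr).
\]
\end{definition}

A morphism $\varphi\colon C\to D(B)_\infty$ has a class $[\varphi]\in H_\A(B)$. Each
reparametrization $\eta$ gives a natural transformation $\eta^*$ of $H_\A$. Each
morphism $\chi\colon C^*(\A')\to C$ from a second such bundle gives a natural
transformation $\chi^*\colon H_\A\to H_{\A'}$.

For $a\in A_+$, let $U_a$ be the open set where $a$ does not vanish. We write
$V\Subset U_a$ for an open set with compact closure in $U_a$. If $J$ is an
invariant ideal of $B$, we say that $\varphi\colon C\to D(B)_\infty$ is
\emph{$J$-full} when
\[
(J(V)\otimes\Oo)_\infty\subseteq\gen{\varphi(a)}\qquad
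\text{for all }a\in A_+\text{ and }V\Subset U_a.
\]
If $J=B$, we simply say \emph{full}.

\begin{lemma}\label{full}
Let $\varphi,\psi\colon C\to D(B)_\infty$ be morphisms, with $\varphi$ being
$J$-full. Then every positive contraction $b\in(J\otimes\Oo)_\infty$ commuting with
$\psi(C)$ equals $v^*v$ in $\End(\psi)$ for some $v\in\Hom(\psi,\varphi)$.
\end{lemma}
\begin{proof}
By a partition of unity, $a\in A_+$ is a limit of finite sums of elements of the
ideals $A(V)$, with $V\in S$ and $V\Subset U_a$. As $\psi$ is graded,
$b\psi(A(V))\subseteq(J(V)\otimes\Oo)_\infty$. So $b\psi(a)\in\gen{\varphi(a)}$,
and Theorem~\ref{key} applies.
\end{proof}

Apply Theorem~\ref{exist} to the $G$-algebra $C_0(X)$, and embed $\Oo_2\otimes\K$
into $\Oo$. We obtain a morphism
\[
\theta\colon C\to D(C_0(X))\qquad\text{with}\quad
\gen{\theta(a)}=C_0(U_a)\otimes\Oo.
\]
For $V\Subset U_a$ and small $\delta$, the ideal generated by
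$(\theta(a)-\delta)_+$ contains $C_0(V)\otimes\Oo$. By Lemma~\ref{uniform},
$\theta$ is full as a morphism into $D(B^+)$, for every $B$. Define
\[
\R(B)=\{b\in(B\otimes\Oo)_\infty: b\text{ commutes with }\theta(C)\}\big/
\{b:b\theta(C)=0=\theta(C)b\},
\]
where the products are taken in $D(B^+)_\infty$.

\begin{proposition}\label{functor}
There is a natural isomorphism $H_\A(B)\cong K_0(\R(B))$. The functor $H_\A$ is
split exact, Morita invariant and homotopy invariant.
\end{proposition}
\begin{proof}
Equivariant homomorphisms commute with multiplication by $\theta(C)$. So a split
exact sequence of $G$-algebras gives split exact sequences of the numerators and of
the denominators in the definition of $\R$. Hence $\R$ and $K_0\circ\R$ are split
exact.

The algebra $\R(B^+)$ is $\End(\theta)$, with $\theta$ regarded as a morphism into
$D(B^+)_\infty$. By Lemma~\ref{full}, every morphism $\psi$ into $D(B^+)_\infty$
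satisfies $\psi\precsim\theta$. Thus the classes of such morphisms are the
Murray--von Neumann classes of projections over $\R(B^+)$, and
$N(B^+)\cong K_0(\R(B^+))$ naturally. The first two assertions follow.

Let $p\in\mathcal M(L)$ be a full invariant projection. It acts as a multiplier of
$\R(L)$, and $p\R(L)p=\R(pLp)$. For Morita invariance it suffices to show that this
corner is full. Let $L'$ be the $G$-algebra obtained by formally adjoining
$C_0(X)p$ and $C_0(X)(1-p)$ to $L$. Then $\theta$ and $p\theta$ are morphisms into
$D(L')$. For $V\Subset U_a$ and small $\delta$, the ideal generated by
$p(\theta(a)-\delta)_+$ contains $L(V)\otimes\Oo$. So $p\theta$ is $L$-full, by
Lemma~\ref{uniform}. Let $b\in(L\otimes\Oo)_\infty$ be a positive contraction
commuting with $\theta(C)$. Lemma~\ref{full} gives $v\in\Hom(\theta,p\theta)$ with
$v^*v=b$. Then $w=pvb^{1/2}$ defines an element of $\R(L)$ with $w=pw$ and
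$w^*w=b^2$. Hence the corner is full.

Finally, fix $B$. The functor $P\mapsto H_\A(B\otimes_{\max}P)$ on ordinary
$C^*$-algebras is split exact and inverts the corner embeddings $P\to P\otimes\K$.
Every such functor is homotopy invariant, by \cite[Theorem~3.2.2]{H2}. So the
evaluations at $0$ and $1$ induce the same map
$H_\A(C([0,1],B))\to H_\A(B)$.
\end{proof}

\begin{proposition}\label{represent}
Let $B$ be a separable nuclear $G$-algebra which is a continuous field with nonzero
simple fibers. Then $\varphi\mapsto[\varphi]$ is a bijection from the
$\cong$-classes of full morphisms $C\to D(B)_\infty$ onto $H_\A(B)$. A class fixed
by all reparametrizations is represented by a full morphism $C\to D(B)$.
\end{proposition}
\begin{proof}
Let $b$ be strictly positive in $B(U_a)\otimes\Oo$ and let $V\Subset U_a$. For small
$\delta$, the ideal generated by $(b-\delta)_+$ contains $B(V)\otimes\Oo$. By
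Lemma~\ref{uniform}, a morphism $\varphi$ is therefore full if and only if
\begin{equation}\label{constants}
B(U_a)\otimes\Oo\subseteq\gen{\varphi(a)}\qquad\text{for all }a\in A_+.
\end{equation}
In particular, fullness is preserved by reparametrizations, and full morphisms
exist by Theorem~\ref{exist}.

Let $\varphi$ be full. As a morphism into $D(B^+)_\infty$ it is $B$-full, and
$\varphi\cong q\theta$ for a projection $q\in\R(B^+)$. The image of $q$ in
$\R(C_0(X))$ vanishes, so $q\in\R(B)$. The class $[\varphi]$ corresponds to
$[q]\in K_0(\R(B))$. The projection $q$ is properly infinite by \eqref{central},
and it is full in $\R(B)$ by Lemma~\ref{full}.

Conversely, let $q'\in\R(B)$ be a full, properly infinite projection. Then
$q\precsim q'$, so $q'\theta$ is a full morphism into $D(B)_\infty$. Moreover, $q$
and $q'$ are equivalent exactly when $q\theta\cong q'\theta$. By a theorem of Cuntz
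\cite[Proposition~4.1.4]{Ro}, if a $C^*$-algebra contains a full, properly infinite
projection, then its $K_0$-group is the set of equivalence classes of such
projections. This proves the first assertion.

If $\varphi$ is full and $[\eta^*\varphi]=[\varphi]$ for all $\eta$, then
$\eta^*\varphi\cong\varphi$, and Lemma~\ref{one} gives the second assertion.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a second countable Hausdorff \'etale groupoid. Two amenable Kirchberg
bundles over $G$ are isomorphic if and only if they are $\KK^G$-equivalent.
\end{theorem}
\begin{proof}
Necessity is clear. For sufficiency we may assume that the bundles come from
$G$-algebras $A$ and $B$. Let $x\in\KK^G(A,B)$ have inverse $y$. By
Theorem~\ref{absorb} it is enough to show that $\A'=\A\otimes\Oo$ and
$\B'=\B\otimes\Oo$ are isomorphic. These are amenable Kirchberg bundles with
cross-sectional algebras $D(A)$ and $D(B)$. Their identity maps define classes
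\[
1_A\in H_{\A'}(A),\qquad 1_B\in H_{\B'}(B),
\]
which are fixed by all reparametrizations.

By Propositions~\ref{universal} and~\ref{functor}, $\KK^G$ acts on $H_{\A'}$ and
$H_{\B'}$, and this action commutes with every $\eta^*$. So $x_*1_A$ and $y_*1_B$
are also fixed by all reparametrizations. Proposition~\ref{represent} gives full
morphisms
\[
\varphi\colon D(A)\to D(B),\quad\psi\colon D(B)\to D(A)\qquad\text{with}\quad
[\varphi]=x_*1_A,\quad[\psi]=y_*1_B.
\]
The natural transformation $\varphi^*\colon H_{\B'}\to H_{\A'}$ commutes with
$y_*$. Hence
\[
[\psi\varphi]=\varphi^*y_*1_B=y_*\varphi^*1_B=y_*[\varphi]=y_*x_*1_A=1_A.
\]
Both $\psi\varphi$ and the identity satisfy \eqref{constants}, so
$\psi\varphi\cong\id$ by Proposition~\ref{represent}. By symmetry
$\varphi\psi\cong\id$, and Lemma~\ref{two} concludes the proof.
\end{proof}

\section{Relation to twisted groupoids}

We finish by applying the two classification theorems to twisted actions and
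twisted groupoids. The first consequence is an analogue of the theorem of
\cite{PSV}: once $\Oo_2$ is absorbed, only the groupoid remains.

\begin{corollary}\label{onlyG}
If $\A$ and $\B$ are amenable Kirchberg bundles over $G$, then
$\A\otimes\Oo_2\cong\B\otimes\Oo_2$. If $G$ is amenable, this holds for any two
Kirchberg bundles.
\end{corollary}
\begin{proof}
Both actions on primitive ideal spaces are the canonical action of $S$ on $X$.
Apply Theorems~\ref{absorb} and~\ref{O2}, and Proposition~\ref{amen}.
\end{proof}

Kirchberg bundles have stable fibers and so are regular. In the language of
\cite{BE}, Theorem~\ref{main} thus decides when two of the corresponding twisted
actions differ only by a conjugacy and a change of the unitary multipliers
$u_s\in\mathcal M(\A_s)$.

Now let $\Sigma$ be a twist over $G$, with Fell line bundle $L_\Sigma$. Recall that
twisted principal groupoids correspond to $C^*$-diagonals. These exist, for
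instance, in every classifiable simple $C^*$-algebra \cite{ES}.

\begin{corollary}\label{twists}
Let $G$ be amenable and principal, and let $\Sigma$ and $\Sigma'$ be twists over
$G$.
\begin{enumerate}
\item $L_\Sigma\otimes\Oo\cong L_{\Sigma'}\otimes\Oo$ if and only if $L_\Sigma$ and
$L_{\Sigma'}$ are $\KK^G$-equivalent.
\item $L_\Sigma\otimes\Oo_2\otimes\K$ is isomorphic to the trivial bundle
$G\times(\Oo_2\otimes\K)$.
\item If $X$ is compact, then $L_\Sigma\otimes\Oo_2\cong G\times\Oo_2$. In
particular, there is a $C(X)$-linear isomorphism
\[
C^*(G,\Sigma)\otimes\Oo_2\cong C^*(G)\otimes\Oo_2
\]
carrying $C(X)\otimes\Oo_2$ onto itself, and there is a continuous homomorphism
$\Sigma\to\mathcal U(\Oo_2)$ which maps $(z,u)\in\mathbb T\times X$ to $z1$.
\end{enumerate}
\end{corollary}
\begin{proof}
The bundle $L_\Sigma\otimes\Oo$ is an amenable Kirchberg bundle. It is
$\KK^G$-equivalent to $L_\Sigma$, because $\Oo$ is $\KK$-equivalent to $\mathbb C$.
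So (1) follows from Theorem~\ref{main} and (2) from Corollary~\ref{onlyG}.

For (3), let $\Phi$ be an isomorphism as in (2) and put
$q=1\otimes1\otimes e_{11}$. The projections $\Phi(q)$ and $q$ in
$C(X)\otimes\Oo_2\otimes\K$ are full, and each is equivalent to two copies of
itself. Hence they are equivalent. Conjugating $\Phi$ by a partial isometry which
implements the equivalence, and restricting to the corners, gives an isomorphism
$\Phi_0\colon L_\Sigma\otimes\Oo_2\to G\times\Oo_2$. Identify $\Sigma$ with the unit
circle bundle of $L_\Sigma$. The required homomorphism is
$\sigma\mapsto\Phi_0(\sigma\otimes1)$.
\end{proof}

It is shown in \cite{BE} that the cocycle $\omega$ of the twisted action attached to
$(G,\Sigma)$ can be made to satisfy Sieben's condition exactly when $\Sigma$ is
topologically trivial. In the situation of Corollary~\ref{twists}(3), this
obstruction vanishes after tensoring with $\Oo_2$, and so does the whole cocycle:
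the multipliers $u_s(\gamma)=\Phi_0^{-1}(\gamma,1)$ satisfy $u_su_t=u_{st}$ for all
bisections $s$ and $t$.

\end{document}
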